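\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cs}{\mathcal{C}_*}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Uniqueness of complete solutions]
{Uniqueness and nonuniqueness of complete solutions\\
for the Loewner--Nirenberg problem\\ and the Yamabe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider complete conformal metrics of scalar curvature $-1$ on an arbitrary
domain $\Sn\setminus K$, $n\geq3$, and decide when such a metric is unique.
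First, we prove uniqueness if deleting a set of zero $(1+2/n,n/2)$-capacity
never lowers the $(2,(n+2)/4)$-capacity of a relatively open part of $K$.
We then prove that in every other case there is a continuum of such metrics as
soon as there is one. This happens for an explicit Cantor set.
Finally, the same condition decides the uniqueness of the instantaneously
complete Yamabe flow starting from the round metric; for $n=3$ our uniqueness
statement requires a lower bound on the scalar curvature at positive times.
In particular, Topping's uniqueness theorem for surfaces fails on domains of
the round sphere in every dimension $n\geq3$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $n\geq3$, let $\Omega$ be a domain in the round sphere $\Sn$, and let
$K:=\Sn\setminus\Omega$ be nonempty. The Loewner--Nirenberg problem asks for a
metric $g$ on $\Omega$, conformal to the round metric, such that
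\begin{equation}\label{eq:LN}
	R_g=-1\ \mbox{ in }\Omega,\qquad (\Omega,g)\mbox{ is complete},
\end{equation}
where $R_g$ is the scalar curvature. In this paper we determine all domains
on which the solution of \eqref{eq:LN} is unique.

The question of existence is settled. If $K$ is a smooth submanifold, a solution
exists exactly when $\dim K>(n-2)/2$; see Loewner and Nirenberg \cite{LN},
V\'eron \cite{Ve} and Aviles and McOwen \cite{AM}. For general $K$,
Labutin \cite{La} showed that a solution exists if and only if
\begin{equation}\label{eq:wiener}
	\int_0^1\left(\frac{\C(K\cap B(\xi,r))}{r^{(n-2)/2}}\right)^{\frac{2}{n-2}}
	\frac{dr}{r}=\infty\quad\mbox{ for every }\xi\in K,
\end{equation}
where $\C$ is the $(2,(n+2)/4)$-capacity. A different capacity governs the
scalar-flat problem: Karakhanyan \cite{Ka} showed that $\Omega$ carries a
complete scalar-flat conformal metric if and only if the
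$(1+2/n,n/2)$-capacity $\Cs(K)$ vanishes.

Less is known about uniqueness. On surfaces it always holds, by the
Ahlfors--Schwarz lemma. For $n\geq3$ it holds when the boundary is smooth;
see \cite{LN} and Mazzeo \cite{Mz}. The Schwarz lemma of Yau \cite{Ya} needs
no regularity of $K$, but it assumes that the curvature of the unknown metric
is bounded below. Pigola, Rigoli and Setti \cite{PRS} replaced this assumption
by stochastic completeness, which is again a condition on the unknown.
Marcus and V\'eron \cite{MV09} proved uniqueness in very general open sets for
a different boundary condition, the blow-up of the conformal factor.
To our knowledge, the literature contains neither a uniqueness theorem for
\eqref{eq:LN} on general domains nor a counterexample.

There is a parallel question for the Yamabe flow
\begin{equation}\label{eq:YF}
	\partial_t g=-R_g\,g\ \mbox{ in }\Omega\times[0,T),\qquad
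	g(t)\mbox{ is complete for }0<t<T.
\end{equation}
Such flows are called \emph{instantaneously complete}. On a surface, every
initial metric has one by Giesen and Topping \cite{GT}, and only one by
Topping \cite{To}. For $n\geq3$, Schulz proved uniqueness among rotationally
symmetric flows on hyperbolic space \cite{S1}, and found the threshold
$\dim K>(n-2)/2$ for existence on the complement of a submanifold \cite{S2}.
For the related fast diffusion equation on abstract manifolds, stochastic
incompleteness is a known cause of nonuniqueness; see Grillo, Ishige and
Muratori \cite{GIM}.

We give a necessary and sufficient condition for uniqueness in \eqref{eq:LN}
(Theorem \ref{th:LN}). It compares the two capacities $\C$ and $\Cs$ on $K$.
It holds for a large class of rough sets (Corollary \ref{cor:dens}), but it
fails for a Cantor set in each dimension (Corollary \ref{cor:cantor}).
The same condition answers the question for \eqref{eq:YF}
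(Theorem \ref{th:YF}), with one restriction when $n=3$
(Remark \ref{rem:three}).

Our starting point is the method of Takahashi and Yamamoto \cite{TY} for the
heat equation with absorption outside a moving submanifold. They take the
linear potential of a measure on the singular set and subtract a lower order
term to get a sub-solution. This yields a family of \emph{weak singularities},
which behave like the linear potential and lie below the strong singularity.
(Potentials of this kind were used for the singular Yamabe problem by Kato and
Nayatani \cite{KN}.) We observe that a weak singularity can be complete.
Put $e(r):=r^{-(n-2)/2}\mu(B(\xi,r))$ for a measure $\mu$ on $K$. Roughly,
$\mu$ produces a weak singularity under the first of the conditions
\[
	\int_0^1 e(r)^{\frac{4}{n-2}}\frac{dr}{r}<\infty,\qquad
	\int_0^1 e(r)^{\frac{2}{n-2}}\frac{dr}{r}=\infty,
\]
and the metric is complete under the second. For the volume measure of a
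submanifold, $e(r)$ behaves like a power of $r$ and the conditions exclude each
other. On a general compact set they are compatible. Our main result says that
this gap is the only source of nonuniqueness.

The paper is arranged as follows. Section \ref{sec:results} fixes notation and
states the theorems. Sections \ref{sec:uni}, \ref{sec:non} and \ref{sec:flow}
prove them, using facts that are established afterwards.
In Section \ref{sec:uni} we show that a complete super-solution is strongly
singular outside a $\Cs$-null subset of $K$, and deduce a Schwarz lemma.
In Section \ref{sec:non} we construct complete weak singularities.
Section \ref{sec:flow} reduces the flow to the elliptic problem.
Section \ref{sec:cap} contains the facts on capacities, and
Section \ref{sec:pot} the estimates of linear potentials.

\section{Main results}\label{sec:results}
Throughout the paper,
\[
	p:=\frac{n+2}{n-2},\qquad p':=\frac{p}{p-1}=\frac{n+2}{4},\qquad
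	a:=\frac{2}{n-2}=\frac{p-1}{2}.
\]
We project stereographically from a point of $\Omega$, the \emph{pole}.
Then $K$ is a compact subset of $\R^n$, and $\Omega':=\R^n\setminus K$ is
connected. Let $G(x)=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$,
and write $G\mu:=G*\mu$. Measures are nonnegative, finite and compactly
supported, and $|\mu|$ is the total mass. Balls $B(x,r)$ are open.

For $A\subset\R^n$ we define the Riesz capacities
\[
\begin{aligned}
	\C(A)&:=\inf\left\{\textstyle\int f^{p'}dx;\ f\geq0,\ Gf\geq1\mbox{ on }A\right\},\\
	\Cs(A)&:=\inf\left\{\textstyle\int f^{n/2}dx;\ f\geq0,\
	|\cdot|^{1+\frac2n-n}*f\geq1\mbox{ on }A\right\}.
\end{aligned}
\]
The abbreviation q.e.\ means outside a $\C$-null set. Our condition on $K$ is
\begin{equation}\label{eq:C}\tag{C}
	\C((K\cap D)\setminus E)=\C(K\cap D)
	\quad\mbox{ whenever $D$ is open and }\Cs(E)=0.
\end{equation}
It does not depend on the pole, by Lemma \ref{lem:quasi} below.
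In the following statements all metrics are smooth and conformal to the round
metric.

\begin{theorem}\label{th:LN}
Let $n\geq3$, and suppose that \eqref{eq:LN} has a solution.
Then the following are equivalent.
\begin{itemize}
\item[(i)] $K$ satisfies \eqref{eq:C}.
\item[(ii)] If $g$ and $\tilde g$ are metrics on $\Omega$ such that $g$ is
complete and $R_{\tilde g}\leq-1\leq R_g$, then $\tilde g\leq g$.
\item[(iii)] The solution of \eqref{eq:LN} is unique.
\end{itemize}
If they fail, then \eqref{eq:LN} has a continuum of solutions.
\end{theorem}

\begin{theorem}\label{th:YF}
Let $n\geq3$.
\begin{itemize}
\item[(i)] Suppose that $K$ satisfies \eqref{eq:C}. Let $g_1$ and $g_2$ solve
\eqref{eq:YF} with $g_1(0)=g_2(0)$. If $n=3$, suppose also that their scalar
curvatures are bounded below on $\Omega\times J$ for each compact
$J\subset(0,T)$. Then $g_1\equiv g_2$.
\item[(ii)] For each solution $\hat g$ of \eqref{eq:LN} there is a solution of
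\eqref{eq:YF} with $T=\infty$ which starts from the round metric and satisfies
$R_{g(t)}\geq-1/t$ and $g(t)/t\to\hat g$ as $t\to\infty$.
Distinct metrics $\hat g$ give flows which differ at every $t>0$.
\item[(iii)] If \eqref{eq:LN} has no solution, then no solution of
\eqref{eq:YF} starts from the round metric.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:three}
The initial metric in (i) is arbitrary. We do not know whether the extra
hypothesis for $n=3$ can be dropped. The flows in (ii) satisfy it, so that
\eqref{eq:C} is sharp within this class also for $n=3$.
\end{remark}

Both alternatives occur. We write $\Hm^d_\infty$ for the Hausdorff content.

\begin{corollary}\label{cor:dens}
Suppose that for q.e.\ $\xi\in K$ there is $d>(n-2)/2$ such that
\begin{equation}\label{eq:dens}
	\limsup_{r\to0}r^{-d}\,\Hm^d_\infty(K\cap B(\xi,r))>0.
\end{equation}
Then \eqref{eq:C} holds, and \eqref{eq:LN} has at most one solution.
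This applies if $K$ is a countable union of Lipschitz submanifolds of any
dimensions, and if $n=3$ and no component of $K$ is a point.
\end{corollary}

\begin{corollary}\label{cor:cantor}
For every $n\geq3$ there is a Cantor set $K\subset\Sn$ for which \eqref{eq:LN}
has a continuum of solutions, and the round metric on $\Omega$ is the initial
value of a continuum of instantaneously complete Yamabe flows.
The same is true for some set $K$ which is the closure of its interior.
\end{corollary}

We now fix the analytic setting. For a function $u>0$ on $\Omega'$, put
\[
	g_u:=\tfrac{4(n-1)}{n-2}\,u^{2a}|dx|^2,\qquad\mbox{so that}\quad
	R_{g_u}=-u^{-p}\Delta u.
\]
We call $u$ a \emph{factor} if $g_u$ extends to a continuous metric on $\Omega$.
This means that $u$ is continuous and that
\[
	m(u):=\lim_{|x|\to\infty}u(x)/G(x)
\]
exists in $(0,\infty)$. A factor is \emph{complete} if
$\int_\gamma u^a|dx|=\infty$ for every locally rectifiable curve $\gamma$ which
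eventually leaves each compact subset of $\Omega$. By the Hopf--Rinow theorem
for length spaces, the $g_u$-distance from a point is then a proper function on
$\Omega$. The equation $R_{g_u}=-1$ reads
\begin{equation}\label{eq:ell}
	\Delta u=u^p.
\end{equation}
A \emph{complete super-solution} is a complete factor with $\Delta u\leq u^p$ in
$\mathcal{D}'(\Omega')$. A point is removable for bounded solutions and for
continuous super-solutions, so these notions do not depend on the pole.

For a compact set $A\subset\R^n$, let $U_A$ be the largest nonnegative solution
of \eqref{eq:ell} on $\Sn\setminus A$. We put $U_A:=\infty$ on $A$,
$U_\emptyset:=0$ and $U:=U_K$. The following facts are standard; see \cite{LN}
and \cite[Section 2.1]{La}. The function $U_A$ is monotone and subadditive in
$A$. It dominates every sub-solution on $\R^n\setminus A$ that vanishes at
infinity, and it tends to $\infty$ at the boundary of each closed ball contained
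in $A$. If $\Omega_j$ is a smooth exhaustion of $\Omega$, then the largest
solutions $U^j$ on $\Omega_j$ blow up on $\partial\Omega_j$ and decrease to $U$.
In particular, \eqref{eq:LN} is solvable if and only if $U$ is a complete factor.

Our sub-solutions are built from the following measures. The inequality that
defines them is taken from Maz'ya and Verbitsky \cite{MaV}.

\begin{definition}
A measure $\mu$ is \emph{admissible} if $G((G\mu)^p)\leq\frac12G\mu$ on $\R^n$.
\end{definition}

For such $\mu$, the function $\underline{u}_\mu:=G\mu-G((G\mu)^p)$ satisfies
\begin{equation}\label{eq:sub}
	\tfrac12G\mu\leq\underline{u}_\mu\leq G\mu,\qquad
	\Delta\underline{u}_\mu=(G\mu)^p\geq\underline{u}_\mu^p
	\quad\mbox{ outside }\operatorname{supp}\mu.
\end{equation}
Hence $U_A\geq\frac12G\mu$ if $\operatorname{supp}\mu\subset A$.
Lengths are measured by the Wolff potential of $\Cs$,
\[
	W\mu(\xi):=\int_0^1\mu(B(\xi,r))^a\,\frac{dr}{r^2}.
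\]

\section{Uniqueness of complete metrics}\label{sec:uni}
In Subsection \ref{ss:schwarz} we derive uniqueness from a lower bound for
complete super-solutions. The lower bound is proved in Subsection \ref{ss:exc}.

\subsection{A Schwarz lemma}\label{ss:schwarz}
The next proposition holds for every $K$.

\begin{proposition}\label{pro:key}
For each complete super-solution $u$ there is a Borel set $E\subset K$ such that
$\Cs(E)=0$ and $m(u)\geq c\,\C(K\setminus E)$, where $c=c(n)>0$.
\end{proposition}

We postpone its proof and draw the consequence first. The convexity argument
below is adapted from Marcus and V\'eron \cite{MV98}.

\begin{proposition}\label{pro:schwarz}
If \eqref{eq:C} holds, then every complete super-solution $u$ satisfies
$u\geq U$.
\end{proposition}

\begin{proof}
Proposition \ref{pro:key}, \eqref{eq:C} with $D=\R^n$ and Lemma \ref{lem:upper}
give
\[
	m(u)\geq c\,\C(K)\geq c_1m(U),\qquad c_1=c_1(n)>0.
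\]
Thus $U/u\leq1/c_1$ at the pole. The ratio $U/u$ and the condition \eqref{eq:C}
are independent of the pole, and any point of $\Omega$ can serve as the pole.
Hence $u\geq c_1U$ everywhere.

Let $\kappa\in(0,1]$ be the largest number such that $u\geq\kappa U$ for all
complete super-solutions $u$. Given such $u$, put
$\tilde u:=(1+\kappa)u-\kappa U$. Then $\tilde u\geq\kappa u$, so $\tilde u$ is
a complete factor. Since $u$ is a convex combination of $\tilde u$ and $U$,
\[
	\Delta\tilde u\leq(1+\kappa)u^p-\kappa U^p\leq\tilde u^p.
\]
Therefore $\tilde u\geq\kappa U$, that is, $u\geq\frac{2\kappa}{1+\kappa}U$.
The maximality of $\kappa$ forces $\kappa=1$.
\end{proof}

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(ii)$\Rightarrow$(iii)} in Theorem \ref{th:LN}]
In (ii), the factor of $\tilde g$ is a sub-solution, hence at most $U$.
Under (i), the factor of $g$ is at least $U$ by Proposition \ref{pro:schwarz}.
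This proves (ii). Applying (ii) in both directions to two solutions gives (iii).
\end{proof}

\subsection{The exceptional set}\label{ss:exc}
Fix a complete super-solution $u$ and put $V:=u^{p-1}$. Then
$\Delta u\leq Vu$ in $\Omega'$, and $V=O(|x|^{-4})$ at infinity.
The words polar and thin refer to classical potential theory \cite{AG}.

\begin{lemma}\label{lem:liou}
Let $\phi\geq0$ be bounded and continuous on $\Omega'$, and let it vanish at
infinity. If $\Delta\phi\geq V\phi$ on $\{\phi>0\}$, then $\phi\equiv0$.
\end{lemma}

\begin{proof}
For $\eps>0$ put $\psi:=(\phi-\eps u-\eps)_+$. On $\{\psi>0\}$ we have
$\Delta\psi\geq V(\phi-\eps u)\geq0$, so $\psi$ is subharmonic in $\Omega'$.
The set $\{\psi>0\}$ is bounded, and $u\leq\eps^{-1}\sup\phi$ on it.
Let $\rho$ be the $g_u$-distance from a fixed point, and put
$\zeta:=\min\{1,(2-\rho/R)_+\}$. Then $|\nabla\zeta|\leq Cu^a/R$, and
$\zeta\psi$ has compact support in $\Omega'$ by completeness.
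The Caccioppoli inequality gives
\[
	\int\zeta^2|\nabla\psi|^2dx\leq4\int\psi^2|\nabla\zeta|^2dx\leq C_\eps R^{-2}.
\]
Letting $R\to\infty$, we see that $\psi$ is constant, hence zero.
Now let $\eps\to0$.
\end{proof}

Let $V_j:=V$ on $\{d(\cdot,K)>1/j\}$ and $V_j:=0$ elsewhere. Let $G_j$ be the
Green operator of $-\Delta+V_j$ on $\R^n$. Its kernel is symmetric, decreases
in $j$, and is at most $G(x-y)$. Fix $\chi\in C_0^\infty(\Omega')$ with
$\chi\geq0$ and $\chi\not\equiv0$, and define
\[
	\theta:=\lim_{j\to\infty}G_j\chi\ \mbox{ on }\R^n,\qquad
	E:=\{\xi\in K;\ \theta(\xi)>0\}.
\]
The functions $G\chi-G_j\chi=G(V_jG_j\chi)$ increase to $G\chi-\theta$, which is
therefore superharmonic on $\R^n$. Thus $\theta$ is Borel and finely continuous.
In $\Omega'$ it is continuous and solves $(-\Delta+V)\theta=\chi$.

\begin{lemma}\label{lem:E1}
The set $E$ is polar. Moreover, $u\geq\frac12G\mu$ for every admissible measure
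$\mu$ supported in $K\setminus E$.
\end{lemma}

\begin{proof}
For a measure $\mu$ on $K$, the function $H_\mu:=\lim_jG_j\mu$ is a nonnegative
solution of $\Delta H=VH$ in $\Omega'$. By symmetry,
\begin{equation}\label{eq:dual}
	\int\chi H_\mu\,dx=\int\theta\,d\mu.
\end{equation}
If $G\mu$ is bounded, then $H_\mu=0$ by Lemma \ref{lem:liou}, and so
$\mu(E)=0$. Hence $E$ is polar.

Next, let $\mu$ be admissible and supported in $K\setminus E$. Then $H_\mu=0$
by \eqref{eq:dual} and the Harnack inequality. Put
$\phi_j:=(\underline{u}_\mu-u-G_j\mu)_+$. On $\{\phi_j>0\}$ we have
$\underline{u}_\mu>u$, and therefore
\[
	\Delta\phi_j\geq\underline{u}_\mu^p-u^p-V_jG_j\mu\geq V\phi_j.
\]
Also $\phi_j\leq G\mu-G_j\mu=G_j(V_jG\mu)$. The last function is bounded and
vanishes at infinity, since $V_jG\mu$ is bounded and $O(|x|^{-n-2})$.
Lemma \ref{lem:liou} gives $\underline{u}_\mu\leq u+G_j\mu$.
We let $j\to\infty$ and use \eqref{eq:sub}.
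\end{proof}

The next proof tests completeness along rays that avoid a thin set.
This device also appears in Ma and Qing \cite{MQ}.

\begin{lemma}\label{lem:E2}
$\Cs(E)=0$.
\end{lemma}

\begin{proof}
Fix $s>0$ and consider the bounded open set $A:=\{x\in\Omega';\theta(x)>s\}$.
We claim that there is a measure $\mu$ such that
\begin{equation}\label{eq:maj}
	u\leq G\mu\quad\mbox{ a.e. in }A.
\end{equation}
Let $G_V$ be the minimal Green operator of $-\Delta+V$ on $\Omega'$.
Lemma \ref{lem:liou} applied to $\theta-G_V\chi\geq0$ shows that
$\theta=G_V\chi$ in $\Omega'$. Exhaust $A$ by open sets $A_k\Subset A$.
Since $u$ is a positive super-solution of $-\Delta+V$, its reduced function on
$A_k$ is a potential $G_V\lambda_k$. Here $\lambda_k$ is supported in
$\overline{A_k}$, and $G_V\lambda_k\leq u$ with equality on $A_k$. Hence
$u\leq G\lambda_k$ on $A_k$, and
\[
	s|\lambda_k|\leq\int\theta\,d\lambda_k=\int\chi\,G_V\lambda_k\,dx
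	\leq\int\chi u\,dx.
\]
Along a subsequence, $\lambda_k$ converges weakly to a measure $\mu$, and
$G\lambda_k\to G\mu$ in $L^1_{\mathrm{loc}}(\R^n)$. This proves \eqref{eq:maj}.

Let $\xi\in K$ satisfy $\theta(\xi)>s$. The set $\{\theta\leq s\}\cup E$ is thin
at $\xi$, by fine continuity and Lemma \ref{lem:E1}, and it contains $K$.
By a theorem of Deny \cite{De} (see also \cite[Chapter 7]{AG}), if a set is thin
at $\xi$, then almost every open ray from $\xi$ has an initial segment which
misses it. These segments lie in $A$, and they have infinite $g_u$-length.
By \eqref{eq:maj} and polar coordinates,
\[
	\int_{B(\xi,1/2)}(G\mu)^a|x-\xi|^{1-n}dx=\infty.
\]
Lemma \ref{lem:ray} gives $W\mu(\xi)=\infty$. Thus $\Cs(K\cap\{\theta>s\})=0$ by
(P3) in Section \ref{sec:cap}. Taking $s=1,1/2,1/3,\ldots$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
By Lemma \ref{lem:adm}, each compact $A\subset K\setminus E$ supports an
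admissible measure of mass $c_0\C(A)$. Lemma \ref{lem:E1} then gives
$m(u)\geq\frac12c_0\C(A)$. We take the supremum over $A$ and recall
Lemma \ref{lem:E2}.
\end{proof}

\section{Nonuniqueness of complete metrics}\label{sec:non}
We first finish the proof of Theorem \ref{th:LN}, and then give the examples.

\subsection{Complete weak singularities}
The solution constructed below is modeled on $U$ near one part of $K$ and on a
linear potential near the rest.

\begin{proposition}\label{pro:non}
Suppose that $U$ is complete and that \eqref{eq:C} fails.
Then \eqref{eq:ell} has a complete solution $v\not\equiv U$ on $\Omega$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:quasi}, there is a set $E\subset K$, quasi-open in $K$, with
$\Cs(E)=0<\C(E)$. If $\omega$ is as in Definition \ref{def:quasi} and
$\C(\omega)<\C(E)$, then $E\setminus\omega$ is a Borel set of positive capacity.
So we can fix a compact $F\subset E$ with $\C(F)>0$.

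Fix $R$ with $K\subset B(0,R)$ and a point $x_0$ with $|x_0|=2R$.
Lemma \ref{lem:adm} gives $U_F(x_0)>0$. For compact $A\subset B(0,R)$ we have
$U_A\leq U_{\overline{B(0,R)}}$. Hence the Harnack inequality on the sphere and
Lemma \ref{lem:upper} give
\begin{equation}\label{eq:x0}
	U_A(x_0)\leq C_1\C(A),\qquad C_1=C_1(n,R).
\end{equation}
Choose $0<\eps<\C(F)$ with $(C_1+1)\eps<U_F(x_0)$.

\emph{Construction.}
Take an open set $\omega\subset B(0,R)$ with $\C(\omega)<\eps$ such that
$E\cup(K\cap\omega)$ is relatively open in $K$. Choose $\delta>0$ so small that
this set contains $K\cap\{d(\cdot,F)\leq\delta\}$. Define the compact sets
\[
	K_0:=K\cap\{d(\cdot,F)\geq\delta\},\qquad
	F_1:=(K\cap\{d(\cdot,F)\leq\delta\})\setminus\omega.
\]
Then $F\setminus\omega\subset F_1\subset E$, so that $\Cs(F_1)=0<\C(F_1)$.
Proposition \ref{pro:evans} provides an admissible measure $\nu\neq0$ on $F_1$
with $W\nu=\infty$ q.e.\ on $F_1$. After multiplying $\nu$ by a small constant,
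we have $G\nu(x_0)<\eps$. Enlarge $\omega$ to an open set
$\tilde\omega\subset B(0,R)$ such that
\[
	\C(\tilde\omega)<\eps,\qquad W\nu=\infty\mbox{ on }F_1\setminus\tilde\omega.
\]
Let $A_k\subset\tilde\omega$, $k\geq1$, be increasing finite unions of closed
balls whose interiors exhaust $\tilde\omega$, and put
$K_k:=K_0\cup(K\cap A_k)$. The functions $U_{K_k}\leq U$ increase to a solution
$U'$ on $\Omega$. By \eqref{eq:sub}, $\max\{U',\underline{u}_\nu\}$ is a
sub-solution in $\Omega'$, and it lies below the super-solution $U'+G\nu$.
Hence there is a solution $v$ with
\begin{equation}\label{eq:v}
	\max\{U',\tfrac12G\nu\}\leq v\leq U'+G\nu\quad\mbox{ in }\Omega'.
\end{equation}
By these bounds, $g_v$ extends smoothly to the pole and dominates a positive
multiple of the round metric.

\emph{Completeness.}
Suppose that a curve of finite $g_v$-length leaves every compact subset of
$\Omega$. Then it converges to a point $\xi\in K$.
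If $d(\xi,F)>\delta$ or $\xi\in\tilde\omega$, then $K\cap B\subset K_k$ for some
ball $B$ centered at $\xi$ and some $k$. Thus
\[
	U\leq U_{K_k}+U_{K\setminus B}\leq v+C\leq C'v\quad\mbox{ near }\xi,
\]
which contradicts the completeness of $U$.
Otherwise $\xi\in F_1\setminus\tilde\omega$. With $r=|x-\xi|$, \eqref{eq:v} gives
\[
	v(x)^a\geq c\left(\nu(B(\xi,r))\,r^{2-n}\right)^a=c\,\nu(B(\xi,r))^ar^{-2}.
\]
Since $W\nu(\xi)=\infty$, the length is again infinite. Hence $v$ is complete.

\emph{Comparison with $U$.}
Put $S:=\lim_kU_{A_k}$, which equals $\infty$ on $\tilde\omega$, and
\[
	\phi:=(U_F-S-G\nu)_+\quad\mbox{ on }\R^n\setminus F.
\]
Each $(U_F-U_{A_k})_+$ is subharmonic on $\R^n\setminus F$, because $U_{A_k}$
blows up on $\partial A_k$. These functions decrease in $k$, and $G\nu$ is
superharmonic. So $\phi$ is subharmonic on $\R^n\setminus F$.
By \eqref{eq:x0} and the choice of $\eps$, we have $\phi(x_0)>0$.

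Assume that $v\equiv U$. Then $U_F\leq v\leq U_{K_0}+S+G\nu$ in $\Omega'$, and so
$\phi\leq U_{K_0}$ in $\Omega'$. In the $\delta/2$-neighborhood of $F$, the
function $U_{K_0}$ is bounded, and $K$ is contained in $\tilde\omega\cup F_1$.
Now $\phi=0$ on $\tilde\omega\setminus F$, and $F_1$ has Lebesgue measure zero by
(P4). By the sub-mean value property, $\phi$ is bounded near $F$.
The set $F$ is polar, also by (P4). Thus $\phi$ extends to a subharmonic
function on $\R^n$ which vanishes at infinity. This contradicts $\phi(x_0)>0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:LN}]
If (i) fails, then (iii) fails by Proposition \ref{pro:non}.
Take $x_1$ and any number $b$ with $v(x_1)<b<U(x_1)$. The solution on $\Omega_j$
with boundary value $v+s(U-v)$, $s\in[0,1]$, lies between $v$ and $U$ and
depends continuously on $s$. For some $s=s_j$ it equals $b$ at $x_1$.
A subsequence converges to a solution on $\Omega$ which equals $b$ at $x_1$.
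It is complete because it is at least $v$.
\end{proof}

\subsection{A Cantor set}
\begin{proof}[Proof of Corollary \ref{cor:cantor}]
Put $\ell_k:=(k+1)2^{-nak}$. Since $na>2$, we have
$2^{-na}\leq\ell_{k+1}/\ell_k\leq2^{1-na}<1/2$. Start from the unit cube, and
replace each cube of side $\ell_k$ by its $2^n$ corner cubes of side
$\ell_{k+1}$. Let $F$ be the resulting Cantor set, and let $\sigma$ give mass
$2^{-nk}=(\ell_k/(k+1))^{1/a}$ to each cube of generation $k$. Then
\[
	C^{-1}\frac{r}{\log(e/r)}\leq\sigma(B(\xi,r))^a\leq C\frac{r}{\log(e/r)},
	\qquad\xi\in F,\ 0<r\leq1.
\]
Thus $W\sigma=\infty$ on $F$, and $\Cs(F)=0$ by (P3).
On the other hand, the integral $\int_0^\infty\sigma(B(\xi,r))^{2a}r^{-3}dr$ is
bounded on $F$. For a compact $A\subset F$, (P3) therefore gives
$\|G(\sigma|_A)\|_{L^p}^p\leq C\sigma(A)$. If $Gf\geq1$ on $A$, then
$\sigma(A)\leq\|f\|_{L^{p'}}\|G(\sigma|_A)\|_{L^p}$. Hence
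$\C(A)\geq c\,\sigma(A)$. Applying Lemma \ref{lem:adm} to
$A=F\cap\overline{B(\xi,r)}$, we obtain
\begin{equation}\label{eq:cantor}
	U_F(x)^a\geq\frac{c}{r\log(e/r)},\qquad\xi\in F,\ r=|x-\xi|\leq1.
\end{equation}
So for $K=F$ the function $U$ is complete, while \eqref{eq:C} fails with
$D=\R^n$ and $E=F$. Theorems \ref{th:LN} and \ref{th:YF} (ii) give the first
assertion.

For the second, let $K$ be the union of $F$ and of disjoint closed balls in
$\R^n\setminus F$ which accumulate exactly on $F$. We take the radii so small
that $\C(K\setminus F)<\C(F)$. Then \eqref{eq:C} fails again. The function $U$
dominates $U_F$ and the largest solution outside each ball, so it is complete.
\end{proof}

\section{Instantaneously complete flows}\label{sec:flow}
For $g(t)=g_{u(\cdot,t)}$, the Yamabe flow is the equation
\begin{equation}\label{eq:par}
	\partial_t(u^p)=p'\Delta u.
\end{equation}
The primitive $w(\cdot,t):=p'\int_0^tu(\cdot,s)\,ds$ satisfies
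\begin{equation}\label{eq:w}
	\Delta w=u^p-u(\cdot,0)^p,\qquad u=\partial_tw/p'.
\end{equation}
All functions of this section transform like factors under a change of the
pole, and smoothness on $\Omega$ is understood in this sense.

\subsection{Uniqueness}
We extend Proposition \ref{pro:schwarz} to functions of $(x,t)$ by minimizing
in $t$.

\begin{lemma}\label{lem:par}
Assume \eqref{eq:C}. Let $w$ be smooth on $\Omega\times(0,T)$ and satisfy
$\Delta w\leq(\partial_tw/p')_+^p$. Suppose that for each $\tau\in(0,T)$ there is
a complete factor $w^\tau$ with $w(\cdot,t)\geq w^\tau$ for $t\geq\tau$.
Then $w\geq t^{p'}U$.
\end{lemma}

\begin{proof}
Let $0<\tau<t_1<t_2<T$. Take a smooth nonincreasing function $\psi$ with
$\psi=1$ on $[\tau,t_1]$, $\psi>0$ on $[\tau,t_2)$ and $\psi(t_2)=0$.
Since $(p'-1)p=p'$, the function $\beta(t):=(t-\tau)^{p'}\psi(t)$ satisfies
$(\beta'/p')_+^p\leq\beta$. Define
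\[
	\hat w(x):=\min_{\tau<t<t_2}\frac{w(x,t)}{\beta(t)}.
\]
Locally in $\Omega$, the minimum is attained in a fixed compact subinterval.
So $\hat w$ is a locally semiconcave factor. It is complete, because
$\hat w\geq w^\tau/\max\beta$.

Let $x$ be a point at which $\hat w$ is twice differentiable, and let $t$ be a
minimizing time. Then $\partial_tw(x,t)=\hat w(x)\beta'(t)$, and
$w(\cdot,t)/\beta(t)$ touches $\hat w$ from above at $x$. Hence
\[
	\Delta\hat w(x)\leq\frac{\Delta w(x,t)}{\beta(t)}
	\leq\frac{(\beta'(t)/p')_+^p}{\beta(t)}\,\hat w(x)^p\leq\hat w(x)^p.
\]
This holds almost everywhere, and the singular part of $\Delta\hat w$ is
nonpositive by semiconcavity. Thus $\hat w$ is a complete super-solution.
Proposition \ref{pro:schwarz} gives $w(\cdot,t_1)\geq(t_1-\tau)^{p'}U$, and we
let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:YF} (i)]
Let $u_i$ be the factor of $g_i$, let $w_i$ be its primitive, and put
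$z:=w_1-w_2$.

We first check that $w_2(\cdot,\tau)$ is complete for $\tau\in(0,T)$.
If $n\geq4$, then $a\leq1$, and Jensen's inequality gives
$w_2(\cdot,\tau)^a\geq c_\tau\int_0^\tau u_2^a\,dt$. It remains to integrate
along a curve. If $n=3$, the curvature bound gives
$\partial_tg_2\leq C_\tau g_2$ on $[\tau/2,\tau]$, and so
$w_2(\cdot,\tau)\geq c_\tau u_2(\cdot,\tau)$.

We next claim that
\begin{equation}\label{eq:z}
	z\leq t^{p'}U.
\end{equation}
Put $Z:=\lambda(t+\eps)^{p'}U^j$ with $\lambda>1$ and $\eps>0$. Then $z<Z$ at
$t=0$ and near $\partial\Omega_j$. At a first point of contact, which we may
assume is not the pole, $\partial_tz\geq\partial_tZ>0$ and
$\Delta z\leq\Delta Z$. But there $u_1>u_2$, and \eqref{eq:w} gives
\[
	\Delta z=u_1^p-u_2^p\geq(\partial_tz/p')^p\geq(\partial_tZ/p')^p
	=\lambda^{p-1}\Delta Z>\Delta Z.
\]
So $z<Z$. Letting $\lambda\to1$, $\eps\to0$ and $j\to\infty$ proves
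\eqref{eq:z}.

For $k\geq0$ put $\tilde w_k:=w_2-kz$. By \eqref{eq:w} and the convexity of
$s\mapsto s_+^p$,
\[
	\Delta\tilde w_k\leq(1+k)u_2^p-ku_1^p\leq((1+k)u_2-ku_1)_+^p
	=(\partial_t\tilde w_k/p')_+^p.
\]
Suppose that $k=0$ or that $w_2\geq(k+\frac12)z$. Then
$\tilde w_k\geq w_2/(2k+1)$. Since $w_2$ increases in $t$, Lemma \ref{lem:par}
applies to $\tilde w_k$. With \eqref{eq:z} it gives $\tilde w_k\geq z$, that is,
$w_2\geq(k+1)z$. By induction this holds for $k=0,\frac12,1,\frac32,\ldots$.
Hence $z\leq0$. By symmetry $w_1\equiv w_2$, and so $u_1\equiv u_2$.
\end{proof}

\subsection{Flows starting from the round metric}
Let $h$ be the factor of the round metric. It is bounded and superharmonic.
Put $b(t):=t^{1/(p-1)}$. If $v>0$ solves \eqref{eq:ell}, then $bv$ solves
\eqref{eq:par}, and $h+bv$ is a super-solution, because
\begin{equation}\label{eq:super}
	\partial_t(h+bv)^p\geq\partial_t(bv)^p=p'\Delta(bv)\geq p'\Delta(h+bv).
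\end{equation}

\begin{proof}[Proof of Theorem \ref{th:YF} (ii) and (iii)]
Let $v$ be the factor of $\hat g$. Let $u_j$ solve \eqref{eq:par} in
$\Omega_j\times(0,\infty)$ with the positive data $h+bv$ on the parabolic
boundary. Comparison with the shrinking sphere, with $bv$ and with $h+bv$ gives
\begin{equation}\label{eq:trap}
	\max\left\{(1-n(n-1)t)_+^{1/(p-1)}h,\ bv\right\}\leq u_j\leq h+bv.
\end{equation}
So the equation is locally uniformly parabolic, independently of $j$.
By the standard theory \cite{LSU}, $u_j$ exists for all time, and a subsequence
converges to a solution $u$ which is smooth on $\Omega\times[0,\infty)$ and
satisfies \eqref{eq:trap}. This flow starts from $h$, is complete for $t>0$, and
satisfies $u/b\to v$ as $t\to\infty$.

For $\lambda>1$, the function $u_j(x,\lambda t)/b(\lambda)$ solves
\eqref{eq:par} with smaller data than $u_j$, and so lies below $u_j$.
Hence $g(t)/t$ is nonincreasing, which means that $R_{g(t)}\geq-1/t$.

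Suppose that the flows obtained from $v$ and $\tilde v$ agree at some $t>0$.
Then $|v-\tilde v|\leq h/b(t)$ by \eqref{eq:trap}. Lemma \ref{lem:liou}, with
$V=v^{p-1}$ and $\phi=(\tilde v-v)_+$, gives $\tilde v\leq v$. By symmetry
$\tilde v=v$. This proves (ii).

Finally, let $u$ be any solution of \eqref{eq:par} starting from $h$.
By \eqref{eq:super}, we may compare it with $h+b(t+\eps)U^j$ on $\Omega_j$.
In the limit, $u\leq h+bU$. If $\C(K)=0$, then $U\equiv0$ by
Lemma \ref{lem:upper} and the Harnack inequality, and $u(\cdot,t)\leq h$ is not
complete. If $\C(K)>0$, then $U\geq ch$ by Lemma \ref{lem:adm}, so the
completeness of $u(\cdot,t)$ implies that of $U$. This proves (iii).
\end{proof}

\section{Capacitary facts}\label{sec:cap}
We list the results of nonlinear potential theory that we use, and derive three
consequences.

\subsection{Known results}
All of the following can be found in Adams and Hedberg \cite{AH}.
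On subsets of a fixed ball, $\C$ and $\Cs$ are comparable to the Bessel
capacities $C_{2,p'}$ and $C_{1+2/n,n/2}$ used there.
\begin{itemize}
\item[(P1)] Both capacities are countably subadditive, outer regular, and inner
regular on Borel sets. A bi-Lipschitz map changes them by at most a constant
factor. If $0\leq f\in L^{p'}$, then the restriction of $Gf$ to the complement
of some open set of arbitrarily small $\C$-capacity is continuous
(Chapter 2, Sections 5.2 and 6.1).
\item[(P2)] A compact set $A$ supports a measure $\mu_A$ with $|\mu_A|=\C(A)$ and
$G((G\mu_A)^{p-1})\leq C(n)$ on $\R^n$. For each $\eps>0$ there is
$\eta\in C_0^\infty(\R^n)$ with $0\leq\eta\leq1$, $\eta=1$ near $A$ and
$\int|D^2\eta|^{p'}dx\leq C(n)\C(A)+\eps$ (Sections 2.5, 2.6 and 3.3).
\item[(P3)] For every measure $\mu$ we have $\Cs(\{W\mu=\infty\})=0$ and
\[
	\|G\mu\|_{L^p}^p\leq
	C(n)\int\!\!\int_0^\infty\mu(B(\xi,r))^{2a}\frac{dr}{r^3}\,d\mu(\xi).
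\]
If $\mu\neq0$ and $\Cs(\operatorname{supp}\mu)=0$, then
$\int W\mu\,d\mu=\infty$ (Hedberg and Wolff \cite{HW}; Sections 4.5 and 6.3).
\item[(P4)] Let $d>(n-2)/2$. If $\Cs(A)=0$, then $\Hm^d(A)=0$; in particular $A$
is polar. If $\Hm^{(n-2)/2}(A)<\infty$, then $\C(A)=0$. If $A\subset B(\xi,r)$
and $\Hm^d_\infty(A)\geq sr^d$ with $s>0$, then
$\C(A)\geq c(n,d,s)r^{(n-2)/2}$ (Section 5.1).
\item[(P5)] If $0\leq f\in L^{p'}$, then $Gf$ is $(2,p')$-finely continuous q.e.
In particular, for q.e.\ $\xi$ with $Gf(\xi)<1$ we have
$\C(\{Gf\geq1\}\cap B(\xi,r))=o(r^{(n-2)/2})$ as $r\to0$ (Section 6.4).
\end{itemize}

\subsection{The condition (C)}
The condition \eqref{eq:C} has the form of the stability criteria in
\cite[Section 11.4]{AH}, and it admits a similar reformulation.

\begin{definition}\label{def:quasi}
A set $E\subset K$ is \emph{quasi-open in $K$} if for each $\eps>0$ there is an
open set $\omega$ with $\C(\omega)<\eps$ such that $E\cup(K\cap\omega)$ is
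relatively open in $K$.
\end{definition}

\begin{lemma}\label{lem:quasi}
The condition \eqref{eq:C} holds if and only if every $\Cs$-null set which is
quasi-open in $K$ is $\C$-null. In particular, \eqref{eq:C} does not depend on
the pole.
\end{lemma}

\begin{proof}
Assume \eqref{eq:C}, and let $E$ be quasi-open in $K$ with $\Cs(E)=0$. Write
$E\cup(K\cap\omega)=K\cap D$ with $D$ open. Then
\[
	\C(E)\leq\C(K\cap D)=\C((K\cap D)\setminus E)\leq\C(\omega)<\eps.
\]
Conversely, let $D$ be open and $\Cs(E)=0$. Let $0\leq f\in L^{p'}$ satisfy
$Gf\geq1$ on $(K\cap D)\setminus E$. The set $K\cap D\cap\{Gf<1\}$ lies in $E$ and
is quasi-open in $K$ by (P1). So it is $\C$-null, and
$\C(K\cap D)\leq\int f^{p'}dx$. This gives \eqref{eq:C}.
The last assertion follows from (P1), since a change of the pole is
bi-Lipschitz on a neighborhood of $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dens}]
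Let $D$, $E$ and $f$ be as in the second half of the last proof, and let
$\xi\in K\cap D$ satisfy \eqref{eq:dens}. By (P4), \eqref{eq:dens} remains true
for $(K\cap D)\setminus E$ in place of $K$, and hence
\[
	\limsup_{r\to0}r^{-(n-2)/2}\,\C(\{Gf\geq1\}\cap B(\xi,r))>0.
\]
By (P5), $Gf\geq1$ q.e.\ on $K\cap D$, and \eqref{eq:C} follows.
A Lipschitz submanifold of dimension $d$ is $\C$-null if $d\leq(n-2)/2$, and
satisfies \eqref{eq:dens} at each of its points otherwise. A nondegenerate
continuum satisfies \eqref{eq:dens} with $d=1$, which exceeds $(n-2)/2$ when
$n=3$.
\end{proof}

\subsection{An upper bound for the largest solution}
The following estimate is known. The argument goes back to Baras and Pierre
\cite{BP}; see also \cite[Section 2.3]{La}.

\begin{lemma}\label{lem:upper}
$m(U_A)\leq C(n)\C(A)$ for every compact set $A\subset\R^n$.
\end{lemma}

\begin{proof}
Take $\eta$ from (P2) and put $\zeta:=(1-\eta)^{2p'}$. Then
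$|\Delta\zeta|\leq C\zeta^{1/p}(|\Delta\eta|+|\nabla\eta|^2)$.
Green's formula on large balls and Young's inequality give
\[
	m(U_A)+\int\zeta U_A^p\,dx=\int U_A\Delta\zeta\,dx
	\leq\int\zeta U_A^p\,dx+C\int\left(|\Delta\eta|^{p'}+|\nabla\eta|^{2p'}\right)dx.
\]
By the Gagliardo--Nirenberg inequality, the last term is at most
$C\int|D^2\eta|^{p'}dx$.
\end{proof}

\section{Singular solutions of the Laplace equation}\label{sec:pot}
This section proves the three statements on $G\mu$ that were used above.

\subsection{Admissible measures}
\begin{lemma}\label{lem:adm}
There is $c_0=c_0(n)>0$ such that every compact set $A$ supports an admissible
measure of mass $c_0\C(A)$. The class of admissible measures on $A$ is closed
under weak limits, under multiplication by numbers in $[0,1]$, and under
countable convex combinations of finite mass.
\end{lemma}

\begin{proof}
One of $|x-y|$ and $|y-z|$ is at least $|x-z|/2$. Hence
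\[
	G(x-y)G(y-z)\leq2^{n-2}G(x-z)\left(G(x-y)+G(y-z)\right).
\]
We multiply by $(G\mu_A(y))^{p-1}$ and integrate with respect to
$dy\,d\mu_A(z)$. By (P2), $G((G\mu_A)^p)\leq C(n)G\mu_A$. So $c_0\mu_A$ is
admissible if $c_0^{p-1}C(n)\leq1/2$.

If $\mu_j\to\mu$ weakly, then $G\mu_j\to G\mu$ a.e.\ along a subsequence.
By Fatou's lemma, admissibility passes to the limit almost everywhere, and then
everywhere, since both sides are superharmonic. The other two properties follow
from $p>1$ and Jensen's inequality.
\end{proof}

On a compact $\Cs$-null set there is a measure whose Wolff potential is infinite
on the whole set; this is the basis of \cite{Ka}. We need a measure which is
also admissible, and we obtain it by a constrained minimization.

\begin{proposition}\label{pro:evans}
Let $F$ be compact with $\Cs(F)=0<\C(F)$. Then there is an admissible measure
$\nu$ on $F$ such that $W\nu=\infty$ q.e.\ on $F$.
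\end{proposition}

\begin{proof}
Fix $i\geq1$. Let $\mathcal{P}$ be the set of admissible measures on $F$ of mass
$\delta_i:=2^{-i}c_0\C(F)$. By Lemma \ref{lem:adm}, it is nonempty, convex and
weakly compact. For $0<s<1/2$ put
\[
	\mathcal{E}_s(\mu):=\int_s^{1/2}\!\!\int_{\R^n}\mu(B(x,r))^{1+a}\,dx\,
	\frac{dr}{r^{n+2}}.
\]
This functional is weakly continuous on $\mathcal{P}$ by dominated convergence.
Fubini's theorem gives
\[
	\mathcal{E}_s(\mu)\geq c\int\!\!\int_s^{1/2}\mu(B(\xi,r/2))^a
	\frac{dr}{r^2}\,d\mu(\xi).
\]
So by (P3), $\mathcal{E}_s(\mu)$ increases to $\infty$ as $s\to0$ for each
$\mu\in\mathcal{P}$. By compactness, $\min_{\mathcal{P}}\mathcal{E}_s\to\infty$.

Let $\mu$ be a minimizer and $\sigma\in\mathcal{P}$. The derivative of
$\mathcal{E}_s((1-t)\mu+t\sigma)$ at $t=0$ is nonnegative. Therefore
\[
	\min_{\mathcal{P}}\mathcal{E}_s
	\leq\int_s^{1/2}\!\!\int\mu(B(x,r))^a\sigma(B(x,r))\,dx\,\frac{dr}{r^{n+2}}
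	\leq C\int W\mu\,d\sigma.
\]
Taking $s$ small, we obtain $\mu_i\in\mathcal{P}$ such that
$\int W\mu_i\,d\sigma>i2^{ia}\delta_i$ for all $\sigma\in\mathcal{P}$.
The set $Z_i:=F\cap\{W\mu_i\leq i2^{ia}\}$ is compact, because $W\mu_i$ is lower
semicontinuous, and it supports no element of $\mathcal{P}$.
Lemma \ref{lem:adm} shows that $c_0\C(Z_i)<\delta_i$.

The measure $\nu:=\sum_{i\geq1}2^{-i}\mu_i$ is admissible, and
$W\nu\geq2^{-ia}W\mu_i$. Thus $F\cap\{W\nu\leq N\}\subset Z_i$ for all $i\geq N$.
This set is therefore $\C$-null for every $N$.
\end{proof}

\subsection{Lengths along rays}
An estimate of the following type is also used in the scalar-flat problem
\cite{Ka}.

\begin{lemma}\label{lem:ray}
If $W\mu(\xi)<\infty$, then
$\int_{B(\xi,1/2)}(G\mu)^a|x-\xi|^{1-n}dx<\infty$.
\end{lemma}

\begin{proof}
Put $r_k:=2^{-k}$, $B_k:=B(\xi,r_k)$ and $e_k:=r_k^{-1/a}\mu(B_k)$.
The hypothesis gives $\sum_{k\geq0}e_k^a<\infty$.
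Fix $k\geq1$ and let $\mu'$ be the restriction of $\mu$ to $B_{k-1}$.
Since $a(n-2)=2<n$, Minkowski's inequality (for $a\geq1$) or Jensen's inequality
(for $a<1$) gives
\[
	r_k^{-n}\int_{B_k}(G\mu')^adx\leq C\left(r_k^{2-n}\mu(B_{k-1})\right)^a.
\]
On $B_k$ we also have
$G(\mu-\mu')\leq C|\mu|+C\sum_{i<k}r_i^{2-n}\mu(B_i)$. Hence
\[
\begin{aligned}
	r_k^{1-n}\int_{B_k}(G\mu)^adx
	&\leq Cr_k|\mu|^a+C\Big(\sum_{i<k}2^{-(k-i)/a}e_i\Big)^a\\
	&\leq Cr_k|\mu|^a+C\sum_{i<k}2^{-(k-i)/2}e_i^a.
\end{aligned}
\]
The right-hand side is summable in $k$, which proves the lemma.
\end{proof}

\end{document}
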